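# Convex divisible domains in flag manifolds are symmetric outside real projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjectures of van Limbeek–Zimmer and of Zimmer on convex divisible domains. In a flag manifold of a simple Lie group, other than real projective space, every such domain is symmetric. Divisibility can be weakened to almost-homogeneity. No convexity is needed for real Grassmannians, or more generally for Nagano spaces of real type. We also prove that, in real rank at least two, only Nagano spaces contain proper almost-homogeneous domains.

## 1. Introduction

Let $G$ be a connected noncompact simple real Lie group with trivial centre, $P\neq G$ a parabolic subgroup, and $X=G/P$. A domain (a nonempty connected open set) $\Omega\subset X$ is *proper* if it is bounded in an affine chart, that is, in a translate of the big Bruhat cell. Put $\operatorname{Aut}(\Omega)=\{g\in G:g\Omega=\Omega\}$.

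The domain is *divisible* if a discrete subgroup of $\operatorname{Aut}(\Omega)$ acts cocompactly. It is *almost-homogeneous* if every boundary point is a limit of points $\gamma_nx_n$, with $\gamma_n\in\operatorname{Aut}(\Omega)$ and $x_n$ in a compact subset of $\Omega$. Divisible domains and homogeneous domains are almost-homogeneous.

The manifold $X$ is a *Nagano space* if the unipotent radical of $P$ is abelian. It is then a compact symmetric space, and its noncompact dual embeds in it as a proper homogeneous domain [N]. We call the $G$-translates of this domain *standard*. In a Grassmannian they are the translates of the matrix ball $\{\|A\|<1\}$. A Nagano space has *real type* if the simple restricted root defining $P$ has multiplicity one.

Real projective space, by which we mean $\mathbb{RP}^n$ with $G=\mathrm{PSL}_{n+1}(\mathbb R)$, contains many nonhomogeneous divisible convex domains. The following conjectures say that this is exceptional.

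- Van Limbeek and Zimmer [LZ, §1.1 of the arXiv version] conjectured that bounded convex divisible domains in $\mathrm{Gr}_p(\mathbb K^{p+q})$ are symmetric, for $p,q\ge2$ and $\mathbb K=\mathbb R,\mathbb C,\mathbb H$.
- Zimmer [Z, §2] conjectured that bounded convex divisible domains are homogeneous in every $X$ other than real projective space.
- Galiay [G2, Conjecture 1.9] formulated a version without convexity. It says that proper almost-homogeneous domains exist only in Nagano spaces, and that they are standard except in real projective spaces and conformal spheres.

### Previous results

Frankel's theorem [F] covers convex divisible domains in complex flag manifolds. Van Limbeek and Zimmer [LZ] treated convex divisible domains in $\mathrm{Gr}_p(\mathbb R^{2p})$. Zimmer [Z] excluded proper domains with cocompact automorphism group when $P$ is not maximal.

Proper almost-homogeneous domains were classified in Einstein universes by Chalumeau and Galiay [CG], and in Shilov boundaries of tube type by Galiay [G1]. In [G2], Galiay proves that such domains in higher-rank Nagano spaces of real type are not Gromov hyperbolic, and lists real Grassmannians as an open case. She also announces joint work with Tholozan on divisible domains in complex Nagano spaces.

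### New results

**Theorem.** *Let $\Omega\subset X$ be a proper almost-homogeneous domain.*

**(A)** *If $\operatorname{rank}_{\mathbb R}G\ge2$, then $X$ is a Nagano space.*

**(B)** *If $X$ is a Nagano space of real type, other than real projective space, then $\Omega$ is standard.*

**(C)** *If $\Omega$ is bounded and convex in an affine chart, and $X$ is not real projective space, then $X$ is a Nagano space and $\Omega$ is standard.*

Convexity refers to exponential coordinates on the chart. These define a canonical affine structure when the unipotent radical has nilpotency step at most two. For larger step, (A) shows that there are no domains to consider.

Part (C) proves the first two conjectures in full. Part (B) is new for all $\mathrm{Gr}_p(\mathbb R^{p+q})$ with $p,q\ge2$ and $p+q\ge5$, for the spinor varieties of $\mathrm{SO}(n,n)$ with $n\ge5$, and for the Nagano spaces of $E_{6(6)}$ and $E_{7(7)}$. Parts (A) and (B) prove Galiay's version for every split group $G$.

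We do not classify nonconvex domains when $G$ has rank one, or in Nagano spaces that are not of real type. The rank hypothesis in (A) is necessary (Remark 5).

### Method

The starting idea comes from Jo and Kim's work on the Markus conjecture [JK]. They use singular projective limits of automorphisms, in the sense of Benzécri [B], to pass from limit points on the boundary to continuous symmetry and homogeneity. We use this strategy, but none of their theorems.

We take singular limits simultaneously in a representation and in its dual, and restrict them to small flag submanifolds. This forces the slices of $\Omega$ to be standard, although the automorphisms need not preserve any slice. The slices then produce reflections, and the reflections determine $\Omega$.

Section 5 uses Frankel's observation that a line in a convex domain gives a one-parameter group of translations. The splitting of extreme rays in Proposition 9 is adapted from [CG].

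## 2. Singular limits

### Notation

Fix a Cartan involution $\theta$, with maximal compact subgroup $K$ and Cartan subspace $\mathfrak a$. Let $\Pi$ be a set of simple restricted roots. Write $\mathfrak g^\gamma$ for the root spaces and $\kappa$ for the Killing form.

For $\Sigma\subset\Pi$, let $Q_\Sigma$ be the standard parabolic subgroup whose Levi factor has simple roots $\Sigma$. Write $P=Q_{\Pi\setminus\Theta}=LN$, and let $P^-=LN^-$ be its opposite. The *level* of a root is the sum of its coefficients on $\Theta$.

Let $X^*=G/P^-$, and let $o\in X$ and $\infty\in X^*$ be the base points. A pair in $X\times X^*$ is *transverse* if it lies in the orbit of $(o,\infty)$. The points transverse to $\xi\in X^*$ form the affine chart $A_\xi$, so $A_\infty=N^-o$. For $z$ in $X$ or $X^*$, let $\mathfrak p_z$ be its stabiliser algebra and $\mathfrak n_z=\mathfrak p_z^{\perp}$ the nilradical.

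We use three standard consequences of the Bruhat decomposition.

**(F1)** Any two parabolic subalgebras contain a common conjugate of $\mathfrak a$.

**(F2)** Let $V$ be an irreducible real $\mathfrak g$-module containing a line with stabiliser $P$. One example is the module generated by $\Lambda^{\dim\mathfrak n}\mathfrak n\subset\Lambda^{\dim\mathfrak n}\mathfrak g$. Then $X\subset\mathbb P(V)$ and $X^*\subset\mathbb P(V^*)$, and a pair $(x,\xi)$ is transverse exactly when its lifts satisfy $\tilde\xi(\tilde x)\ne0$. Nonempty open subsets of $X$ and $X^*$ span $V$ and $V^*$. The highest weight $\omega$ satisfies $\omega(\gamma^\vee)>0$ for every root $\gamma$ of $\mathfrak n$.

**(F3)** Put $X_\Sigma=Q_\Sigma o$. Then $X_\Sigma\cap A_\infty=\exp(\mathfrak n^-_\Sigma)o$, where $\mathfrak n_\Sigma^-$ is the sum of the root spaces of $\mathfrak n^-$ supported on $\Sigma$. The group $Q_\Sigma$ is transitive on transverse pairs $(x,\xi)$ with $x\in X_\Sigma$. For $\alpha\in\Theta$, the manifold $\ell_\alpha=X_{\{\alpha\}}$ is a sphere, and $\ell_\alpha\setminus A_\infty=\{s_\alpha o\}$, where $s_\alpha$ is the simple reflection.

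For a proper domain, put
$$\Omega^*=\{\xi\in X^*:\Omega\subset A_\xi\}.$$
This set is $\operatorname{Aut}(\Omega)$-invariant and has nonempty interior. Moving pairs by elements of $G$ near the identity shows that $\Omega^*$ is closed. It also shows that every point of $\operatorname{int}\Omega^*$ is transverse to every point of $\overline\Omega$.

**From now on, $\Omega$ is proper and almost-homogeneous.**

**Lemma 1.** *Let $b\in\partial\Omega$. There is a sequence $\gamma_n\in\operatorname{Aut}(\Omega)$ whose suitably scaled matrices converge to nonzero maps $T$ on $V$ and $T'$ on $V^*$, with the following properties.*

1. *There is a nonzero $Z\in\operatorname{Ad}(G)\mathfrak a$ whose top eigenspaces in $V$ and $V^*$ are $\operatorname{im}T$ and $\operatorname{im}T'$.*
2. *The projective maps $T$ and $T'$ are defined on $\Omega$ and $\operatorname{int}\Omega^*$ respectively, and $b\in T(\Omega)$. The set $E=T'(\operatorname{int}\Omega^*)$ lies in $\Omega^*$ and spans $\operatorname{im}T'$. No point of $E$ is transverse to $b$.*
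3. *Let $Q$ be the parabolic subgroup whose Lie algebra $\mathfrak q$ is the sum of the nonnegative eigenspaces of $\operatorname{ad}Z$. Then $\mathfrak n_b\subset\mathfrak q$. If $\xi\in E$, then $g\xi\in E$ for all $g\in Q$ near the identity.*

*Proof.* Choose $\gamma_nx_n\to b$ with $x_n\to x\in\Omega$. The sequence $\gamma_n$ has no convergent subsequence. Otherwise $\gamma_n^{-1}b\to x$ along it, which gives $b\in\Omega$.

Write Cartan decompositions $\gamma_n=k_ne^{\mu_n}l_n$. After extraction, $k_n\to k$, $l_n\to l$, and $\delta(\mu_n)\to c_\delta\in[0,\infty]$ for each $\delta\in\Pi$. Define $Z_0,\mu\in\mathfrak a$ by
$$(\delta(Z_0),\delta(\mu))=\begin{cases}(0,c_\delta)&c_\delta<\infty,\\(1,0)&c_\delta=\infty.\end{cases}$$
Then $Z_0\neq0$. Every weight is the highest weight minus a sum of simple roots. Hence the scaled matrices converge to
$$T=ke^\mu\pi l,\qquad T'=ke^\mu\pi'l,$$
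where $\pi,\pi'$ are the projections onto the top eigenspaces of $Z_0$. This proves (1), with $Z=\operatorname{Ad}(k)Z_0$.

Choose $\xi\in\Omega^*$ with $\tilde\xi\circ T\ne0$. Then $[\tilde\xi\circ T]=\lim\gamma_n^{-1}\xi$ lies in $\Omega^*$, so $T$ vanishes at no point of $\Omega$. In particular $b=Tx$.

Similarly, choose $y\in\Omega$ with $\tilde y\circ T'\neq0$, viewing $\tilde y$ as a functional on $V^*$. Then $[\tilde y\circ T']=\lim\gamma_n^{-1}y$ lies in $\overline\Omega$, so $T'$ vanishes at no point of $\operatorname{int}\Omega^*$. Thus $E$ is defined, lies in $\Omega^*$, and spans $\operatorname{im}T'$.

The top eigenspace in $V^*$ is dual to the bottom eigenspace in $V$. Since $Z$ is not scalar, $\operatorname{im}T'$ annihilates $\operatorname{im}T$. This proves (2).

For $g\in Q$ near the identity, write $g=kug_0k^{-1}$, with $u$ in the unipotent radical of $k^{-1}Qk$ and $g_0$ centralising $Z_0$. The element $u$ acts trivially on $\operatorname{im}\pi'$, and $g_0$ commutes with $\pi'$. Hence $gT'=T'g'$, where $g'=l^{-1}e^{-\mu}g_0e^\mu l$ is near the identity. This proves the last assertion of (3).

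Replacing $Z$ by a $Q$-conjugate changes neither $Q$ nor the top eigenspaces. By (F1), we may therefore assume, after conjugation, that $b=o$ and $Z\in\mathfrak a$. Since $\tilde b\in\operatorname{im}T$, we have $\omega(Z)\ge(s_\gamma\omega)(Z)$ for every root $\gamma$. For $\gamma$ a root of $\mathfrak n$, this says $\gamma(Z)\ge0$. So $\mathfrak n_b\subset\mathfrak q$. ∎

In particular, $\Omega$ is *dually convex* in the sense of [Z]: each boundary point is nontransverse to some point of $\Omega^*$.

**Lemma 2.** *Suppose that $N$ has step at most two and that $\Omega$ is bounded and convex in $A_{\xi_0}$. For each $b\in\partial\Omega$ there is $\xi_b\in\Omega^*$ such that $b\notin A_{\xi_b}$ and $\Omega$ is convex in $A_{\xi_b}$.*

*Proof.* We have $\xi_0\in\operatorname{int}\Omega^*$. Take $\xi_b=T'\xi_0$, and write $\gamma_n\xi_0=g_n\xi_b$ with $g_n\to1$. Each $g_n^{-1}\Omega$ is convex in $A_{\xi_b}$.

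Let $z$ lie on a segment in $A_{\xi_b}$ with endpoints in $\Omega$. For large $n$, the set $g_n^{-1}\Omega$ contains fixed neighbourhoods of the endpoints, hence a fixed neighbourhood of $z$. It therefore contains $g_n^{-1}z$ for large $n$, so $z\in\Omega$. ∎

## 3. Flag manifolds that are not Nagano spaces

Fix $\alpha\in\Theta$ and $0\ne u\in\mathfrak g^{-\alpha}$.

**Lemma 3.** *After translating $\Omega$, we have $\overline\Omega\subset A_\infty$ and $o\in\partial\Omega$, and there is a smooth function $\psi$ near $o$ such that*
$$\{\psi>0\}\subset\Omega,\qquad \psi(e^{su}o)=-s.$$

*Proof.* Assume $o\in\Omega$ and $\overline\Omega\subset A_\infty$. Use coordinates $(w,s)\mapsto e^we^{su}o$ on $A_\infty$, where $w$ ranges over an ideal of $\mathfrak n^-$ complementary to $\mathbb Ru$.

Let $b$ minimise $f=s+C|w|^2$ on $\{s\ge0\}\setminus\Omega$. Since $\Omega$ is bounded, the minimum is bounded independently of $C$. For large $C$, the $w$-coordinate of $b$ is therefore small, and so its $s$-coordinate is positive. Put $\psi=f(b)-f$ near $b$, and translate $b$ to $o$ by an element of $N^-$. ∎

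**Proof of (A).** Define $\eta\in\mathfrak n=\mathfrak p^\perp$ by $\kappa(\eta,W)=d\psi_o(W\cdot o)$ for $W\in\mathfrak g$. Since $\kappa(\eta,u)=-1$, the $\mathfrak g^\alpha$-component of $\eta$ is nonzero.

Apply Lemma 1 at $b=o$, and let $\xi\in E$. The orbit of $o$ under the stabiliser of $\xi$ avoids $A_\xi$, hence avoids $\Omega$. So $\psi\le0$ on this orbit near $o$. Differentiating gives $\kappa(\eta,\mathfrak p_\xi)=0$, that is, $\eta\in\mathfrak n_\xi$.

By Lemma 1(3), we also have $\operatorname{Ad}(g^{-1})\eta\in\mathfrak n_\xi$ for all $g\in Q$ near the identity. Differentiate repeatedly in directions of $\mathfrak n\subset\mathfrak q$. It follows that the ideal $\mathfrak i$ of $\mathfrak n$ generated by $\eta$ lies in $\mathfrak n\cap\mathfrak n_\xi$.

The sphere $\ell_\alpha$ contains the points $e^{su}o$, so it meets $\Omega\subset A_\xi$. By (F3), some $g\in Q_{\{\alpha\}}$ sends $\xi$ to $s_\alpha\infty$. Both $\ell_\alpha\setminus A_\xi$ and $\ell_\alpha\setminus A_{s_\alpha\infty}$ equal $\{o\}$, so $g\in Q_{\{\alpha\}}\cap P=Q_\varnothing$. Such an element preserves the nonvanishing of the $\mathfrak g^\alpha$-component of $\eta$.

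We may thus assume $\xi=s_\alpha\infty$. The reflection $s_\alpha$ permutes the positive roots other than $\alpha$ and $2\alpha$. Hence
$$\mathfrak i\subset\mathfrak n\cap\mathfrak n_\xi=\mathfrak g^\alpha\oplus\mathfrak g^{2\alpha}.\tag{1}$$
Write $\eta=y+z$ accordingly, with $y\ne0$.

Suppose that $2\alpha$ is a root. The root system is then $BC_r$ with $r\ge2$, and the simple root $\delta$ adjacent to $\alpha$ has $\delta(\alpha^\vee)=-2$. By $\mathfrak{sl}_2$-theory, $(\operatorname{ad}y)^2w\ne0$ for $0\neq w\in\mathfrak g^\delta$. Since $[y,w]\in\mathfrak n$, the element $[\eta,[y,w]]$ lies in $\mathfrak i$. It has a nonzero component in $\mathfrak g^{\delta+2\alpha}$, contradicting (1).

So $2\alpha$ is not a root, and $[\mathfrak n,\eta]\subset\mathfrak g^\alpha\cap[\mathfrak n,\mathfrak n]=0$. The level-one part of the centre of $\mathfrak n$ is therefore a nonzero $P$-module. It contains a nonzero vector killed by all positive root spaces, and such a vector lies in the highest root space. So the highest root has level one, and $\mathfrak n$ is abelian. ∎

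**Proposition 4.** *If $G$ has rank one and $N$ is not abelian, then $\Omega$ is not bounded and convex in any chart.*

*Proof.* Here $X^*=X$ and $A_\xi=X\setminus\{\xi\}$. Use exponential coordinates $(y,z)\in\mathfrak g^{-\alpha}\oplus\mathfrak g^{-2\alpha}$ on $A_\infty$, and the dilations $d_t(y,z)=(ty,t^2z)$.

We recall the inversion formula from [CDKR]. There are skew-symmetric maps $j_z$, linear in $z$, with $j_z^2=-|z|^2$. An involutive isometry $\iota$ of $G/K$ exchanges $o$ and $\infty$, and the first coordinate of $\iota(y,z)$ is
$$-\frac{(\frac14|y|^2+j_z)y}{\frac1{16}|y|^4+|z|^2}.$$

Suppose that $\Omega$ is bounded and convex in some chart, and normalise it by Lemma 3. Then $\psi(d_t(y,z))=t\langle a,y\rangle+O(t^2)$ for some $a\ne0$. So every finite subset of
$$U=\{(y,z):\langle a,y\rangle>0\}$$
lies in $d_t^{-1}\Omega$ for small $t>0$.

By Lemma 2, each $d_t^{-1}\Omega$ is convex in $A_o$, and it omits $\infty$. Consequently the origin is not in the convex hull of the open set
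$$U'=\iota U=\{(y,z):\langle a,(\tfrac14|y|^2+j_z)y\rangle<0\}.$$
Some nonzero linear form $f_1(y)+f_2(z)$ is therefore nonnegative on $U'$. Since $U'$ is invariant under the dilations, $f_1$ and $f_2$ are each nonnegative on it.

The union of $U'$ and its image under $(y,z)\mapsto(-y,z)$ is dense, so $f_2=0$. The projection of $U'$ to the first factor contains every $y$ with $\langle a,j_zy\rangle\neq0$ for some $z$. These $y$ are dense, so $f_1=0$. This is a contradiction. ∎

**Remark 5.** The domain $U$ is proper, because its complement has interior. It is homogeneous under the group generated by the dilations and the subgroup $\{\langle a,y\rangle=0\}$ of $N^-$. So the rank hypothesis is needed in (A), and also in the first part of [G2, Conjecture 1.9].

## 4. A local criterion in Nagano spaces

From now on $\mathfrak n$ is abelian. Then $\Theta=\{\alpha\}$, and $\alpha$ is conjugate to the highest root under the Weyl group of $L$. Put $m=\dim\mathfrak g^\alpha$, and identify $A_\infty$ with $\mathfrak n^-$.

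A *sphere* will mean a $G$-translate of $\ell_\alpha\cong S^m$. Its stabiliser acts on it by Möbius transformations. The spheres through $o$ are the closures of the $m$-planes in
$$Y=L\cdot\mathfrak g^{-\alpha}.$$
The space $Y$ is a connected flag manifold of $L$, on which the identity component of $K_L=K\cap L$ is transitive. The group $P$ acts on $Y$ through $L$. Let $R\subset\mathfrak n^-$ be the union of the planes $I\in Y$.

Call an element of $P$ a *reflection at $I$* if it fixes $I$ and acts as $-1$ on $T_IY$. For a long root $\gamma$ of $\mathfrak n$, the element
$$\sigma_\gamma=(-1)^{\operatorname{ad}\gamma^\vee}\in L$$
is a reflection at $\mathfrak g^{-\gamma}$. Indeed, $\gamma^\vee$ has only the weights $0,\pm1$ on $\mathfrak l$, and the weight-zero part preserves $\mathfrak g^{-\gamma}$. The element $\sigma_\gamma$ is the image of $-1$ in a root subgroup $\mathrm{SL}_2(\mathbb R)$.

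We recall the classical description of the standard domain [N, L, T]. Normalise the Euclidean norm associated with $-\kappa(\cdot,\theta\cdot)$ so that, for unit $e\in R$, the vectors $-\theta e$ and $e$ are the nilpotent elements of an $\mathfrak{sl}_2$-triple. Every $v\in\mathfrak n^-$ has a singular value decomposition
$$v=\sum\lambda_ie_i,\qquad\lambda_1\ge\lambda_2\ge\dots\ge0,$$
with unit $e_i\in R$ whose $\mathfrak{sl}_2$-triples commute with one another. The standard domain is $D=\{\lambda_1<1\}$. It is homogeneous, its multiples $rD$ are $L$-translates of it, and $D\cap R=\{v\in R:|v|<1\}$. Moreover $e^{\theta v}\infty\in D^*$ whenever $\lambda_1(v)\le1$.

It follows that
$$D\cap R\subset A_\xi\quad\Longrightarrow\quad D\subset A_\xi.\tag{2}$$
To see this, write $\xi=e^{\theta v}\infty$. If $v\neq0$, a computation in $\mathrm{SL}_2$ shows that one of $\pm\lambda_1^{-1}e_1$ is not transverse to $\xi$. Hence $\lambda_1\le1$.

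The *star* of $\Omega$ at $x\in\Omega$ is the family, indexed by the spheres $\ell\ni x$, of the components of $\Omega\cap\ell$ containing $x$.

**Lemma 6.** *Suppose that for each $x\in\Omega$ some standard domain $D_x\ni x$ has the same star at $x$ as $\Omega$. Then $\Omega$ is standard.*

*Proof.* First let $\Omega'$ be any dually convex domain containing the star of a standard domain $D'$ at one of its points. By (2) and homogeneity, $\Omega'^*\subset D'^*$. Thus $D'$ avoids $\partial\Omega'$, and so $D'\subset\Omega'$.

This gives $D_x\subset\Omega$ for every $x$. If $y\in D_x$, the star of $D_x$ at $y$ is contained in that of $\Omega$, hence in $D_y$. Standard domains are dually convex by Lemma 1, so $D_x\subset D_y$. Then $x\in D_y$, and the same argument gives $D_y\subset D_x$. The distinct sets $D_x$ therefore partition the connected set $\Omega$ into open subsets. ∎

**Lemma 7.** *Let $o\in\Omega$, and let $S\subset P$ be the stabiliser of the star at $o$. Then $S$ is compact, so it is $P$-conjugate into $K_L$. If $S$ contains reflections at a dense set of points of $Y$, it is transitive on $Y$.*

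*Proof.* The star is an open subset of the bundle $\{(\ell,x):o,x\in\ell\}$ over $Y$. The stabiliser of an open set is closed, so $S$ is closed.

Consider the set of $\xi$ transverse to every point of the star. It is an $S$-invariant subset of the affine space $N\infty\cong\mathfrak n$. It has interior, because it contains $\Omega^*$. It is bounded, because by (2) it lies in the compact set $(\varepsilon D)^*$ for small $\varepsilon$. The group $P$ acts on $\mathfrak n$ faithfully as a closed group of affine maps. Hence $S$ is compact.

By the principal orbit theorem, on an open dense subset of $Y$ the isotropy group in $S$ acts trivially on the normal space to the orbit. At such a point admitting a reflection, the normal space must be zero. That orbit is open and closed, so it is all of $Y$. ∎

## 5. Convex domains when $m\ge2$

**Proposition 8.** *If $m\ge2$ and $\Omega$ is bounded and convex in a chart, then $\Omega$ is standard.*

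*Proof.* Let $\ell$ be a sphere meeting $\Omega$, and put $\Delta=\Omega\cap\ell$. By (F3), $\Delta$ is a bounded convex open subset of an affine $m$-plane.

*Step 1: $\Delta$ is a round ball.* For $b\in\partial\Delta$, take $\xi_b$ from Lemma 2. By (F3), $\ell\cap A_{\xi_b}=\ell\setminus\{b\}$ is an affine $m$-plane carrying its stereographic affine structure. So $\Delta$ is convex in $\ell\setminus\{b\}$.

Let $b'\neq b$ be another point of $\partial\Delta$. The homothety of $\ell\setminus\{b\}$ with centre $b'$ and ratio $t$ is also the homothety of $\ell\setminus\{b'\}$ with centre $b$ and ratio $1/t$. Convexity in both charts shows that it preserves $\Delta$ for every $t>0$.

Thus $\partial\Delta\setminus\{b\}$ is invariant under positive homotheties centred at any of its points, so it is an affine subspace. Hence $\Delta$ is a half-space in $\ell\setminus\{b\}$.

*Step 2: one-parameter groups.* Let $\mathfrak r_b\subset\mathfrak n_{\xi_b}$ be the space of translations of $A_{\xi_b}$ along $\ell\setminus\{b\}$. Let $\mathfrak s_b\subset\mathfrak r_b$ be the hyperplane parallel to $\partial\Delta$. An open convex set containing a line is invariant under translation along that line. Therefore
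$$\exp\mathfrak s_b\subset\operatorname{Aut}(\Omega).$$

Fix $b\neq b'$ in $\partial\Delta$, and let $\beta$ be the highest root. After conjugation, $\xi_b=\infty$ and $\mathfrak r_b=\mathfrak g^{-\beta}$. This pair is fixed by the opposite minimal parabolic subgroup. By the Bruhat decomposition, we can also arrange $\mathfrak r_{b'}=\mathfrak g^\gamma$ for a long root $\gamma$.

If $\gamma\ne\beta$, these two spaces generate a nilpotent algebra. This is impossible, since their actions on $\ell$ generate the full Möbius algebra. So $\gamma=\beta$. The two spaces generate a copy of $\mathfrak{so}(m+1,1)$ acting faithfully on $\ell$.

Let $H_\ell\subset\operatorname{Aut}(\Omega)$ be generated by $\exp\mathfrak s_b$ and $\exp\mathfrak s_{b'}$. Since $m\ge2$, its Lie algebra is $\mathfrak{so}(m,1)$, and it acts on $\Delta$ as the group of orientation-preserving hyperbolic isometries. In particular, the stabiliser of any $x\in\Delta$ acts on $T_x\ell$ as $\mathrm{SO}(m)$.

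The Lie algebra of $H_\ell$ contains an $\mathfrak{sl}_2$-triple with nilpotent elements in $\mathfrak s_{b'}$ and $\mathfrak s_b$. Its semisimple element is $\beta^\vee$, so $\sigma_\beta\in H_\ell$. This element centralises $\mathfrak g^{\pm\beta}$, so it fixes $\ell$ pointwise. It acts linearly on $A_\infty$. Hence at every $x\in\Delta$ it acts on the space of spheres through $x$ as a reflection at $\ell$.

*Step 3: the stars.* Translate an arbitrary point of $\Omega$ to $o$. By Step 2, the group $S$ of Lemma 7 contains a reflection at every $I\in Y$. After a further translation by $P$, it lies in $K_L$ and is transitive on $Y$. The stabiliser of each $I$ induces all rotations of $I$.

By Step 1, each slice through $o$ is therefore a ball $\{v\in I:|v|<r\}$. By transitivity, $r$ does not depend on $I$. So the star is that of $rD$, and Lemma 6 applies. ∎

## 6. Real type

Assume that $m=1$ and that $X$ is not real projective space. We make no convexity assumption.

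### 6.1. The Plücker module and its quadrics

We take for $V$ the real form of the fundamental module of $\mathfrak g_{\mathbb C}$ attached to $\mathfrak p_{\mathbb C}$. Since $m=1$, the relevant complex simple coroot is $\alpha^\vee$, so $\omega(\alpha^\vee)=1$.

This real form exists. The conjugate module has the same highest weight, so there is an antilinear intertwiner. It preserves the unique $\mathfrak p_{\mathbb C}$-invariant line, so its square is a positive scalar.

For $v\in R$ we have $e^{tv}\tilde o=\tilde o+t\,v\tilde o$. Thus the spheres are projective lines in $\mathbb P(V)$.

The classification of Nagano spaces [KN] leaves the cases below. In each we choose a connected subdiagram $\Sigma\ni\alpha$ whose simple Levi factor is an orthogonal algebra, with $\alpha$ corresponding to its vector representation.

| $\mathfrak g$ | Factor attached to $\Sigma$ |
|---|---|
| $\mathfrak{sl}_{p+q}(\mathbb R)$ on $p$-planes, $p,q\ge2$ | $\mathfrak{sl}_4(\mathbb R)=\mathfrak{so}(3,3)$ |
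| $\mathfrak{so}(p,q)$ on null lines, $p,q\ge2$, $p+q\ge5$ | $\mathfrak{so}(p,q)$ |
| $\mathfrak{so}(n,n)$ on a spinor variety, $n\ge4$ | $\mathfrak{so}(4,4)$ |
| $\mathfrak{sp}_{2n}(\mathbb R)$, $\mathfrak{su}(n,n)$, $\mathfrak{so}^*(4n)$, $n\ge2$ | $\mathfrak{so}(2,3)$, $\mathfrak{so}(2,4)$, $\mathfrak{so}(2,6)$ |
| $\mathfrak e_{7(-25)}$, $\mathfrak e_{6(6)}$, $\mathfrak e_{7(7)}$ | $\mathfrak{so}(2,10)$, $\mathfrak{so}(5,5)$, $\mathfrak{so}(6,6)$ |

Call the translates $X_0=gX_\Sigma$ *quadrics*. The span $V_0\subset V$ of a quadric is the vector representation just mentioned. It carries a nondegenerate symmetric form $B$ of Witt index at least two, $\dim V_0\ge5$, and $X_0$ is the set of null lines in $V_0$. The parabolic subgroup $gQ_\Sigma g^{-1}$ preserves $V_0$, and preserves $B$ up to scale.

We need the following fact:
$$\text{any two spheres through }o\text{ lie in a common quadric.}\tag{3}$$
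By the Bruhat decomposition of $L$, it suffices to move any two long roots of $\mathfrak n$ into the span of $\Sigma$, using the Weyl group of $L$.

For null lines there is nothing to prove. In type $A$ these roots are $e_i-e_j$ with $i\le p<j$. For spinor varieties they are $e_i+e_j$, and in restricted type $C$ they are $2e_i$. In these cases a permutation of the indices suffices.

For $E_{6(6)}$ and $E_{7(7)}$, move the first root to $\alpha$. Its stabiliser has three orbits on the roots of $\mathfrak n$, of sizes $1,10,5$ and $1,16,10$ respectively. The orbits are distinguished by the angle with $\alpha$, and all three angles occur among the roots of $\mathfrak n$ supported on $\Sigma$. This proves (3).

Choose a connected cone $\tilde\Omega\subset V\setminus\{0\}$ over $\Omega$ by requiring one functional from $\operatorname{int}\Omega^*$ to be positive. Lift each $\xi\in\Omega^*$ to a unit functional $\tilde\xi$ positive on $\tilde\Omega$. These lifts form a compact spanning set. Hence
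$$\mathcal O=\{v\in V:\tilde\xi(v)>0\text{ for all }\xi\in\Omega^*\}$$
is an open convex cone whose closure contains no line. Suitable lifts of the automorphisms of $\Omega$ preserve it. By dual convexity,
$$\Omega\text{ is a component of }X\cap\mathbb P(\mathcal O).\tag{4}$$

### 6.2. Slices by quadrics

**Proposition 9.** *Let $X_0$ be a quadric and $\Delta$ a component of $\Omega\cap X_0$. There is an orthogonal splitting $V_0=V_+\oplus V_-$, of signatures $(1,r)$ and $(s,1)$ with $r,s\ge1$, such that*
$$\Delta=\{[u+w]:u\in\mathcal H_+,\ w\in\mathcal H_-\}.$$
*Here $\mathcal H_\pm$ is one sheet of the hyperboloid $\{v\in V_\pm:B(v,v)=\pm1\}$.*

*Proof.* Let $\tilde\Delta\subset\tilde\Omega$ be the cone over $\Delta$. By (4), it is a component of the set of null vectors in $\mathcal O\cap V_0$. Call a nonzero vector a *boundary vector* if it lies in the closure of $\tilde\Delta$ but not in $\tilde\Delta$.

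*Step 1. Every boundary vector $a$ lies in a totally isotropic subspace $F\subset V_0$ such that:*

- *(i) a neighbourhood of $a$ in $F$ lies in $\overline{\mathcal O}$;*
- *(ii) $F$ is spanned by vectors $f$ with $B(f,\cdot)>0$ on $\tilde\Delta$.*

Apply Lemma 1 at $[a]\in\partial\Omega$, choosing signs so that $T\mathcal O\subset\overline{\mathcal O}$. Put $F=V_0\cap\operatorname{im}T$. The set $T\mathcal O$ is open in $\operatorname{im}T$ and contains $a$, which gives (i).

By (F1), we may replace $Z$ by a $Q$-conjugate that preserves $V_0$ and satisfies
$$B(Zv,v')+B(v,Zv')=cB(v,v')$$
for some constant $c$. Let $\lambda_+>\lambda_-$ be its extreme eigenvalues on $V$.

The eigenvalue $\lambda_+$ occurs on $V_0$, with eigenspace $F$. The functionals representing $E$ kill every eigenspace except that of $\lambda_-$, and they do not vanish on $\tilde\Delta$. So $\lambda_-$ also occurs on $V_0$.

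The spectrum on $V_0$ is invariant under $\lambda\mapsto c-\lambda$, so $c=\lambda_++\lambda_-$. Hence $F$ is isotropic, and the restrictions to $V_0$ of the elements of $\operatorname{im}T'$ are exactly the functionals $B(f,\cdot)$ with $f\in F$. Since $E\subset\Omega^*$ spans $\operatorname{im}T'$, (ii) follows.

*Step 2: extreme rays.* Let $C\subset V_0$ be the closed convex hull of $\tilde\Delta$. It is a cone with a compact base.

We have $\tilde\Delta\subset\operatorname{int}C$. Indeed, let a functional be nonnegative on $\tilde\Delta$ and vanish at $x\in\tilde\Delta$. It vanishes on all isotropic planes through $x$, hence on $x^\perp$, so it is a multiple of $B(x,\cdot)$. But $B(x,\cdot)$ changes sign on the null cone near $x$, because $x^\perp/x$ is indefinite. So the functional is zero.

Every extreme ray of $C$ is therefore generated by a boundary vector $a$. We claim that $B(a,\cdot)$ does not vanish on $\tilde\Delta$.

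Suppose that $B(a,x)=0$ with $x\in\tilde\Delta$. For $a'\in F$ near $a$, choose an isometry of $B$ near the identity taking $a$ to $a'$. It takes $x$ to some $x'\in\tilde\Delta$ orthogonal to $a'$. The segment $[x',a')$ consists of null vectors and, by (i), lies in $\mathcal O$. So it lies in $\tilde\Delta$, and $a'\in C$.

Extremality now forces $F=\mathbb Ra$. Then (ii) contradicts $B(a,x)=0$, proving the claim.

*Step 3: the splitting.* Divide the generators $a$ of the extreme rays into two sets $\Lambda_\pm$, according to the sign of $B(a,\cdot)$ on $\tilde\Delta$. If $a\in\Lambda_+$ and $a'\in\Lambda_-$, then $B(a,a')$ is both nonnegative and nonpositive, hence zero.

The spans $V_\pm$ of $\Lambda_\pm$ are thus orthogonal, and together they span $V_0$. Since $B$ is nondegenerate,
$$V_0=V_+\oplus V_-,\qquad C=C_+\oplus C_-,$$
where $C_\pm$ is the convex cone generated by $\Lambda_\pm$.

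We have $\pm B\ge0$ on $C_\pm\times C_\pm$. Therefore $\pm B(v,v)>0$ for nonzero $v$ in the relative interior $C_\pm^\circ$. As $\operatorname{int}C$ contains null vectors, both $V_\pm$ are nonzero. Moreover $\tilde\Delta$ is open in the connected set
$$\mathcal N=\{u+w:u\in C_+^\circ,\ w\in C_-^\circ,\ B(u,u)=-B(w,w)\}.$$

*Step 4: the signatures.* No boundary vector $a=u+w$ has $w\in C_-^\circ$. Otherwise, take $f$ as in (ii). The functional $B(f,\cdot)$ is nonnegative on $C$ and vanishes at $a$. It therefore vanishes at $w$, and hence on $V_-$. This gives $F\subset V_+$, contradicting $a\in F$. Likewise, no boundary vector has $u\in C_+^\circ$.

It follows that $\tilde\Delta$ is closed in $\mathcal N$, so $\tilde\Delta=\mathcal N$. It also follows that every $u\in\partial C_+$ is null. If it were not, a suitable $w\in C_-^\circ$ would make $u+w$ a boundary vector.

Thus $C_+^\circ$ is a component of $\{v\in V_+:B(v,v)>0\}$. This set also contains $-C_+^\circ$, so it is disconnected. Hence $B|_{V_+}$ has exactly one positive square. Since $V_+$ is spanned by null vectors, its signature is $(1,r)$ with $r\ge1$. The same argument applies to $V_-$. ∎

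### 6.3. From slices to reflections

Let $o\in\Omega$. Write $\Omega^*=\exp(\mathcal K)\infty$, where $\mathcal K\subset\mathfrak n$ is compact with nonempty interior. Extend $\omega$ to the character by which $\mathfrak l$ acts on $\tilde o$. The pairing $\langle y,v\rangle=\omega([y,v])$ between $\mathfrak n$ and $\mathfrak n^-$ is a nonzero multiple of the Killing form. Define
$$h(v)=\max_{y\in\mathcal K}\langle y,v\rangle\qquad(v\in R).$$

A functional representing $e^y\infty$ takes the value $s-\langle y,v\rangle$ at $s\tilde o+v\tilde o$. By (4), as $s$ decreases from $+\infty$, the point $[s\tilde o+v\tilde o]$ first leaves $\Omega$ at $s=h(v)$. So **the function $h$ and the star at $o$ determine each other.**

Translating $\Omega$ by $e^y\in N$ adds the linear form $\langle y,\cdot\rangle$ to $h$. Translating it by $g\in L$ replaces $h$ by $h\circ g^{-1}$. Write $h=\varphi+\rho$, with $\varphi$ odd and $\rho$ even. Then $\rho>0$ on $R\setminus\{0\}$.

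Let $J\subset\mathfrak n^-$ be the tangent space of a quadric through $o$. Through $J\cong\tilde o^\perp/\tilde o$, it carries a nondegenerate indefinite form whose null cone is $R\cap J$. Proposition 9 has the following consequence.

**(∗)** *On $R\cap J$, the function $\varphi$ is the restriction of a linear form on $J$. There is an orthogonal splitting $J=J_+\oplus J_-$ into positive and negative definite subspaces such that $\rho(v)=\|v_+\|=\|v_-\|$ on $R\cap J$, where $\|v_\pm\|^2=\pm B(v_\pm,v_\pm)$.*

Indeed, after scaling, write $\tilde o=u+w$ as in the proposition. The lines of $X_0$ through $o$ are $[s(u+w)+u'+w']$, where $u'\in V_+\cap u^\perp$, $w'\in V_-\cap w^\perp$, and $\|u'\|=\|w'\|$. Such a line first leaves $\Delta$ at $s=\|u'\|$. The vector $v\tilde o$ differs from the corresponding $u'+w'$ by a multiple of $\tilde o$ that is linear in $v$. This proves (∗).

**Lemma 10.** *The stabiliser $S$ of the star contains reflections at a dense set of points of $Y$.*

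*Proof.* The function $h$ is Lipschitz on the manifold $R\setminus\{0\}$. By Rademacher's theorem, it is differentiable at both $v$ and $-v$ for almost every $v$. Fix such a $v$. We construct a reflection at $\mathbb Rv$, and for this purpose we may translate $\Omega$ by elements of $P$.

Using $L$, assume $v\in\mathfrak g^{-\alpha}$. Let
$$\mathfrak n^-=M_2\oplus M_1\oplus M_0$$
be the eigenspace decomposition of $-\operatorname{ad}\alpha^\vee$. Then $M_2=\mathbb Rv$ and $T_vR=[\mathfrak l,v]=M_2\oplus M_1$. We can arrange that
$$d\varphi_v=0,\qquad\ker d\rho_v=M_1.\tag{5}$$

The first condition is obtained by adding a linear form to $h$. For the second, let $\mathfrak l_1\subset\mathfrak l$ be the eigenspace of $-\operatorname{ad}\alpha^\vee$ with eigenvalue one. The group $\exp\mathfrak l_1$ fixes $v$. For $0\ne w\in M_1$, the element $W=[v,\theta w]\in\mathfrak l_1$ is nonzero by $\mathfrak{sl}_2$-theory, and
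$$\kappa([W,w],\theta v)=-\kappa(W,\theta W)>0.$$
Since $M_2$ is a line, it follows that $\mathfrak l_1\to\operatorname{Hom}(M_1,M_2)$ is onto. Hence $\exp\mathfrak l_1$ is transitive on the complements of $\mathbb Rv$ in $T_vR$. The space $\ker d\rho_v$ is such a complement, because $d\rho_v(v)=\rho(v)>0$. This gives (5).

We show that $\sigma_\alpha$ preserves $h$. It acts as $-1$ on $M_1$ and as $+1$ on $M_2\oplus M_0$. By (3), it suffices to work in the tangent space $J\ni v$ of an arbitrary quadric through $o$.

The stabiliser algebra of that quadric contains $\mathfrak n$ and $J$, hence contains $\alpha^\vee\in[\mathfrak n,v]$. So $\alpha^\vee$ acts conformally on $J$, and $J=J_2\oplus J_1\oplus J_0$ with $J_i=J\cap M_i$.

The tangent space $v^\perp$ of the null cone of $J$ lies in $T_vR$. Therefore $-\operatorname{ad}\alpha^\vee$ acts by $1$ on the nonzero nondegenerate space $v^\perp/v$. By conformality, $J_i\perp J_j$ unless $i+j=2$. Thus $v^\perp=\mathbb Rv\oplus J_1$, and $\sigma_\alpha$ acts as $-1$ on $J_1$ and as $+1$ on $J_1^\perp$.

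By (5), the linear form in (∗) vanishes on $J_1$, so it is $\sigma_\alpha$-invariant. By (5) and the formula for $\rho$ in (∗),
$$J_1=v^\perp\cap\ker d\rho_v=\{v_+,v_-\}^\perp.$$
Hence $\sigma_\alpha$ preserves $J_+$ and $J_-$ isometrically. It therefore preserves $\rho$ on $R\cap J$ as well. So $\sigma_\alpha\in S$. ∎

### 6.4. Conclusion

**Proof of (B).** Translate an arbitrary point of $\Omega$ to $o$. By Lemmas 7 and 10, after a translation by $P$ the group $S$ lies in $K_L$ and is transitive on $Y$. In terms of the Euclidean norm of Section 4, there are then constants $c>0$ and $c'\ge0$ with
$$\rho(v)=c|v|,\qquad|\varphi(v)|=c'|v|\qquad(v\in R).$$

We claim that $\varphi$ is the restriction of a linear form on $\mathfrak n^-$. This is clear if $c'=0$. Otherwise the unit vectors of $R$, which form a double cover of $Y$, split into two components $R_\pm=\{\varphi=\pm c'\}$. The identity component $K_L^0$ is transitive on each.

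For $v\in R_+$, the set of $w\in R$ with Euclidean product $(v,w)>0$ is a half-cone over a big Bruhat cell of $Y$. It is connected, so its unit vectors lie in $R_+$. Applying this to $-w$ shows that $(v,w)\ge0$ for all $v,w\in R_+$.

Let $e$ be the average of $R_+$ for its invariant measure. Then $(e,\cdot)$ is positive on $R_+$, and constant there by invariance. So $\varphi$ is a multiple of $(e,\cdot)$, proving the claim.

A translation by an element of $N$ now removes $\varphi$, leaving $h(v)=c|v|$. The star at $o$ is then that of $c^{-1}D$. Lemma 6 shows that $\Omega$ is standard. ∎

**Proof of (C).** By (A) and Proposition 4, $X$ is a Nagano space. If $m=1$, apply (B). If $m\ge2$, apply Proposition 8. ∎
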